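\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bv}{{\bf v}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bh}{{\bf h}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bg}{{\bf g}}
\newcommand{\bA}{{\bf A}}
\newcommand{\bV}{{\bf V}}
\newcommand{\bW}{{\bf W}}
\newcommand{\bxi}{{\bm\xi}}
\newcommand{\bet}{{\bm\eta}}
\newcommand{\bze}{{\bm\zeta}}
\newcommand{\bph}{{\bm\phi}}
\newcommand{\bsi}{{\bm\sigma}}
\newcommand{\bTh}{{\bm\Theta}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
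\newcommand{\pd}{\partial}

\title{Symmetrization and Spontaneous Formation of Current Sheets\\ at Bald Patches for Classical and Relativistic MHD Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies the classical and relativistic equations of ideal compressible magnetohydrodynamics (MHD) near a bald patch, that is, a point where a magnetic field line grazes a perfectly conducting wall from inside the plasma. Such points have been expected since the 1980s to generate current sheets. In three dimensions, we prove that if the initial field has a bald patch, then generic smooth compatible data admit no smooth solution on any time interval. For flows with one ignorable coordinate around a conducting cylinder, we construct a weak solution that is smooth away from the grazing field lines and has one-sided limits on them. We then show that arbitrarily small smooth perturbations of a uniform field develop a current-vortex sheet in finite time, and we compute its strength to leading order. The proofs combine (i) the Godunov--Powell symmetrization, (ii) a reduction to wave systems on individual field lines, and (iii) tame estimates in spaces that allow jumps between field lines.
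\end{abstract}

\section{Introduction}

In an ideal plasma the magnetic field is carried by the flow. The release of magnetic energy in solar flares and in the magnetospheres of compact stars is attributed to current sheets, which are surfaces across which the tangential field jumps. Whether smooth ideal motions create such sheets is a long-standing question \cite{Parker}.

The classical and the relativistic ideal MHD equations can both be written as
\begin{equation}\label{mhd}
\pd_t{\bf U}+\sum_{i=1}^3\pd_{x_i}{\bf F}_i({\bf U})={\bf 0},\qquad \nabla\cdot\bB=0,
\end{equation}
with ${\bf U}=(D,{\bf m},\bB,E)$ and
\[
{\bf F}_i=\big(Dv_i,\ v_i{\bf m}-B_i\bh+q{\bf e}_i,\ v_i\bB-B_i\bv,\ (E+q)v_i-(\bv\cdot\bh)B_i\big).
\]
Let $\rho>0$ be the rest-mass density, $s$ the specific entropy and $e(\rho,s)$ the energy density in the rest frame. The gas pressure is $p=\rho e_\rho-e$, and the total pressure is $q=p+\frac12\bh\cdot\bB$. In the classical case,
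\[
D=\rho,\qquad \bh=\bB,\qquad {\bf m}=\rho\bv,\qquad E=e+\tfrac12\rho|\bv|^2+\tfrac12|\bB|^2 .
\]
In the relativistic case $|\bv|<1$, $\gamma=(1-|\bv|^2)^{-1/2}$, and
\begin{gather*}
D=\rho\gamma,\qquad \bh=\gamma^{-2}\bB+(\bv\cdot\bB)\bv,\\
{\bf m}=\big((e+p)\gamma^2+|\bB|^2\big)\bv-(\bv\cdot\bB)\bB,\qquad E=(e+p)\gamma^2-q+|\bB|^2 .
\end{gather*}
We assume that $e$ is smooth with $e_{\rho\rho}>0$ and $e_s>0$. In the relativistic case we also assume $\rho e_{\rho\rho}\le e_\rho$. Ideal gases with adiabatic index in $(1,2]$ are included.

The plasma fills a smooth bounded domain $\Omega$ in $\mathbb R^3$ or in a flat torus, with outer normal $\bn$. The wall is impermeable and perfectly conducting. Since the electric field is $-\bv\times\bB$, this means
\begin{equation}\label{wall}
\bv\cdot\bn=0,\qquad (\bB\cdot\bn)\,\bv={\bf 0}\qquad\text{on }\pd\Omega .
\end{equation}
With $d$ the distance to the wall, a point of $\pd\Omega$ is a \emph{bald patch} \cite{TPD} if
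\begin{equation}\label{bp}
(\bB\cdot\nabla)d=0,\qquad(\bB\cdot\nabla)^2d>0 .
\end{equation}
A conducting ball in a uniform field has bald patches along its whole equator.

Yanagisawa and Matsumura \cite{YM} proved local existence for the classical problem when $\bB\cdot\bn$ vanishes either identically or nowhere; see also \cite{Secchi95}. If $\bB\cdot\bn$ vanishes on only a part of the wall, the boundary matrix changes rank and their theory does not apply. Linear symmetric systems with this feature were studied in \cite{Rauch,NT}. For nonlinear MHD, Secchi \cite{Secchi24} treated a quarter space in which the two kinds of wall meet along an edge, and Guo and Wang \cite{GW} treated planar domains with corners. A static problem with the tangencies of a dipole field, which have the sign opposite to \eqref{bp}, is solved in \cite{SV}.

In solar physics, Low \cite{Low} and Low and Wolfson \cite{LW} argued from sequences of equilibria that current sheets form on the field lines through a bald patch. Field lines on one side are tied to the wall while their neighbors pass over it, so the two families respond differently to a shear. This prediction was examined and debated in \cite{KAD,BCS,TPD}. To our knowledge it has not been proved for the nonlinear compressible evolution, and it has remained open whether \eqref{mhd}--\eqref{wall} is locally solvable for smooth compatible data with a bald patch.

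The aim of this paper is to answer these questions. The findings, all valid for both the classical and the relativistic equations, are the following.
\begin{enumerate}
\item The three-dimensional problem is ill-posed in $C^\infty$ whenever there is a bald patch. For a residual set of velocity perturbations that preserve all compatibility conditions, no smooth solution exists on any time interval (Theorem \ref{thm:non}). No symmetry or smallness is assumed.
\item For flows around a cylinder that do not depend on the axial coordinate, we construct a local weak solution that may jump across the grazing field lines (Theorem \ref{thm:ex}). It conserves entropy and agrees with the Lipschitz solution for as long as the latter exists.
\item The jump does occur. Arbitrarily small, compactly supported, smooth perturbations of a uniform field stay smooth for a while and then carry a current-vortex sheet, whose strength is given explicitly to leading order (Theorem \ref{thm:sheet}).
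\end{enumerate}

Our starting point is the symmetrization of Godunov \cite{Godunov} and Powell \cite{Powell}, in the relativistic form that Wu and Shu \cite{WS} used to design entropy stable schemes; the relativistic entropy variables go back to Ruggeri and Strumia \cite{RS}. Here it serves a different purpose. It gives an $L^2$ estimate that is insensitive to the change of rank. It also shows that neighboring flux surfaces interact only through the total pressure and the normal velocity, so that all other quantities obey wave equations along single field lines.

The existence theorems for current-vortex sheets in \cite{CW,Trakhinin,MSTY} start from data that already contain a sheet. In our setting the data are smooth, and the sheet is created at the wall and remains tangent to it. We borrow the variational formulation from Newcomb \cite{Newcomb}; material coordinates were also used for contact discontinuities by Wang and Xin \cite{WX}. The use of the tangential derivative and the conormal flux as regular unknowns comes from the theory of laminates \cite{CKV,LV}. Our Nash--Moser iteration follows Saint Raymond \cite{SR}.

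Section \ref{sec:sym} presents the symmetrization and the basic energy estimates. Nonexistence of smooth solutions is proved in Section \ref{sec:non}. Section \ref{sec:lin} derives the linear estimates in two dimensions, Section \ref{sec:sheet} constructs the current sheets, and Section \ref{sec:con} concludes.

\section{Symmetrization and Energy Estimates}\label{sec:sym}

\subsection{The Godunov--Powell Form}

Put $\tau=1/D$ and $\ba=\bB/D$. In the classical and the relativistic case, respectively, define
\[
\ell=\frac{|\bv|^2}2-\tau e\Big(\frac1\tau,s\Big)-\frac{|\ba|^2}{2\tau},
\qquad
\ell=-\tau e\Big(\frac1{\gamma\tau},s\Big)-\frac{\gamma^{-2}|\ba|^2+(\bv\cdot\ba)^2}{2\tau}.
\]

\begin{lemma}\label{lem:ell}
The function $\ell(\bv,\ba,\tau,s)$ satisfies
\[
\ell_\bv=\tau{\bf m},\qquad \ell_\ba=-\bh,\qquad \ell_\tau=q,\qquad \bv\cdot\ell_\bv-\ell=\tau E .
\]
Its Hessian in $\bv$ is positive definite, and its Hessian in $(\ba,\tau)$ is negative definite.
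\end{lemma}

\begin{proof}
The identities follow by differentiation. In the relativistic case,
\[
\ell_{\bv\bv}=\gamma e_\rho{\bf I}+\gamma^3(e_\rho-\rho e_{\rho\rho})\bv\bv^\top+\tau^{-1}\big(|\ba|^2{\bf I}-\ba\ba^\top\big)>0 .
\]
With ${\bf c}=\delta\ba-\bB\,\delta\tau$, the Hessian in $(\ba,\tau)$ is the quadratic form
\[
-\tau^{-1}\big(\gamma^{-2}|{\bf c}|^2+(\bv\cdot{\bf c})^2+\rho^2e_{\rho\rho}\,\delta\tau^2\big).
\]
In the classical case $\ell_{\bv\bv}={\bf I}$, and the last formula holds with $\bv={\bf 0}$, $\gamma=1$.
\end{proof}

Following \cite{Godunov,Powell,WS}, we add $(0,\bh,\bv,\bv\cdot\bh)\,\nabla\cdot\bB$ to the left side of \eqref{mhd}. With $\mathfrak d=\pd_t+\bv\cdot\nabla$, the resulting system is equivalent, for Lipschitz solutions, to
\begin{equation}\label{gp}
\begin{aligned}
D\,\mathfrak d(\tau{\bf m})+\nabla q-(\bB\cdot\nabla)\bh&={\bf 0},&\qquad D\,\mathfrak d\ba-(\bB\cdot\nabla)\bv&={\bf 0},\\
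-D\,\mathfrak d\tau+\nabla\cdot\bv&=0,&\mathfrak ds&=0 .
\end{aligned}
\end{equation}
The last equation replaces the energy equation because
$d(\tau E)=\bv\cdot d(\tau{\bf m})+\bh\cdot d\ba-q\,d\tau-\ell_s\,ds$ and $\ell_s\ne0$.

\begin{theorem}\label{thm:stab}
The system \eqref{gp} is symmetric hyperbolic in $\bW=(\bv,\bh,q,s)$. Two Lipschitz solutions of \eqref{mhd}--\eqref{wall} on $[0,T]$ with the same initial magnetic field satisfy
\begin{equation}\label{stab}
\|(\widetilde\bW-\bW)(t)\|_{L^2(\Omega)}\le C\|(\widetilde\bW-\bW)(0)\|_{L^2(\Omega)} .
\end{equation}
Here $C$ depends on $T$, their Lipschitz norms, and a compact set of states containing their values.
\end{theorem}

\begin{proof}
By strict concavity, $(\ba,\tau)\mapsto(\bh,q)$ is a diffeomorphism onto its image. The potential $\Pi(\bW)=\ell+\bh\cdot\ba-q\tau$ has gradient $(\tau{\bf m},\ba,-\tau)$ in $(\bv,\bh,q)$. Its Hessian $\Pi''$ in these variables is the form
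\[
\delta(\tau{\bf m})\cdot\delta\bv+\delta\ba\cdot\delta\bh-\delta\tau\,\delta q .
\]
The mixed derivatives of $\ell$ cancel here, so $\Pi''>0$ by Lemma \ref{lem:ell}. Thus \eqref{gp} reads $D\,{\rm diag}(\Pi'',1)\,\mathfrak d\bW+\sum_i{\bf K}_i\pd_{x_i}\bW={\bf 0}$, where the ${\bf K}_i$ are symmetric and
\begin{equation}\label{form}
\sum_in_i{\bf K}_i\,\delta\bW\cdot\delta\bW=2\,\delta q\,\delta\bv\cdot\bn-2(\bB\cdot\bn)\,\delta\bv\cdot\delta\bh .
\end{equation}
For smooth $\theta(x)$ we have $\frac{d}{dt}\int_{\pd\Omega}\theta\,\bB\cdot\bn=\int_\Omega\nabla\times(\bv\times\bB)\cdot\nabla\theta=0$ by \eqref{wall}. Hence the two solutions have the same $\bB\cdot\bn$ at all times, and \eqref{form} vanishes on $\pd\Omega$ for $\delta\bW=\widetilde\bW-\bW$. This difference solves the symmetric system with right side $O(|\delta\bW|)$. Integration by parts and Gronwall's inequality give \eqref{stab}.
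\end{proof}

\subsection{Second-Order Systems}

In terms of displacements, the same convexity takes the following form.

\begin{definition}
Let $P$ be a first-order spatial differential operator with constant coefficients, and put $\cD\bxi=(\pd_t\bxi,P\bxi,\bxi)$. A square matrix field $\bA$ acting on $\cD\bxi$ is \emph{admissible} if its block on $(\pd_t\bxi,P\bxi)$ is symmetric, its diagonal block $\bA_0$ on $\pd_t\bxi$ is uniformly positive definite, and its diagonal block $\bA_P$ on $P\bxi$ is uniformly negative definite.
\end{definition}

Let $\cD^*$ be the formal adjoint of $\cD$, and let $\cV$ be the closure of $C_c^\infty$ in the norm $\|\bxi\|_{L^2}+\|P\bxi\|_{L^2}$. We consider
\begin{equation}\label{lin}
\cD^*(\bA\cD\bxi+\bg)={\bf 0}.
\end{equation}

\begin{lemma}\label{lem:en}
Let $\bA$ be admissible with $\bA,\pd_t\bA\in L^\infty$, and let $\bg\in H^1(0,T;L^2)$. If $\bxi\in H^1(0,T;\cV)\cap H^2(0,T;L^2)$ solves \eqref{lin} with $\bxi=\pd_t\bxi={\bf 0}$ at $t=0$, then
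\[
\|\cD\bxi(t)\|_{L^2}^2\le C\Big(\|\bg(0)\|_{L^2}^2+\int_0^t\|\pd_t\bg\|_{L^2}^2\Big).
\]
\end{lemma}

\begin{proof}
Move the terms of $\bA\cD\bxi$ that contain $\bxi$ undifferentiated into $\bg$. They vanish at $t=0$, and their time derivatives are $O(|\cD\bxi|)$. Now test \eqref{lin} with $\pd_t\bxi$. The two off-diagonal principal terms cancel by symmetry, so
\[
\frac d{dt}\Big[\tfrac12(\bA_0\pd_t\bxi,\pd_t\bxi)-\tfrac12(\bA_PP\bxi,P\bxi)-(\bg_P,P\bxi)\Big]\le C\big(\|\cD\bxi\|^2+\|\bg\|^2+\|\pd_t\bg\|^2\big),
\]
where $\bg_P$ is the component of $\bg$ paired with $P\bxi$. Gronwall's inequality completes the proof.
\end{proof}

We shall use $P\bxi=(\pd_1\bxi,\nabla\cdot\bxi)$ in three dimensions and $P\bxi=(\pd_1\bxi,\pd_2\xi_2)$ in two. In both cases $\bxi\in\mathbb R^3$, and we write
\begin{equation}\label{flux}
\bA\cD\bxi+\bg=(\bsi^0,\bsi^1,\pi,\bsi^2)\in\mathbb R^3\times\mathbb R^3\times\mathbb R\times\mathbb R^3 .
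\end{equation}

\begin{remark}\label{rem:schur}
The last entry of $P\bxi$ can be eliminated in favor of $\pi$. This replaces $\bA$ by its Schur complement $\bA^\flat$ with respect to a negative diagonal entry. The operation preserves symmetry, does not decrease $\bA_0$, and keeps the spatial block negative definite. Hence $\bA^\flat$ is admissible for $P=\pd_1$, and so is its restriction to the components $\xi_1,\xi_3$.
\end{remark}

\section{Nonexistence of Smooth Solutions in Three Dimensions}\label{sec:non}

Initial data are given as $(D_0,\bv_0,\bB_0,s_0)\in C^\infty(\overline\Omega)$ with $D_0>0$ and $\nabla\cdot\bB_0=0$. They are \emph{compatible} if the formal power series in $t$ determined by \eqref{mhd} satisfies \eqref{wall}.

\subsection{Material Coordinates at a Bald Patch}

Let $x_*$ be a bald patch of $\bB_0$. In flow-box coordinates for $\bB_0$ we have $d=\pd_1d=0$ and $\pd_1^2d>0$ at $x_*$. By the Morse lemma with parameters, a change of $y_1$ gives $d=y_1^2+d_1(y_2,y_3)$, and $\nabla d_1\neq{\bf 0}$. We may therefore choose an orientation-preserving chart $x=\kappa(y)$ with $\kappa(0)=x_*$ in which
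\[
\bB_0\parallel\pd_1\kappa,\qquad \Omega=\{y_2+y_1^2>0\}.
\]
For small $r$, the box $Q=(-r,r)\times(0,r)\times(-r,r)$ lies in $\Omega$. Its face $y_2=0$ touches the wall along the line $y_1=y_2=0$. On the wall, $\bB_0\cdot\bn\ne0$ for $y_1\ne0$. Hence every smooth solution has $\bv={\bf 0}$ on the wall near $x_*$, including this line.

Let $\bet(t,y)$ be the flow of a smooth solution, with $\bet(0,\cdot)=\kappa$, and let $J=\det\nabla\bet$. Along the flow, the last three equations of \eqref{gp} give
\[
D=\widehat D(y)/J,\qquad \bB=\beta(y)\,\pd_1\bet/J,\qquad s=\widehat s(y).
\]
The functions $\widehat D,\beta,\widehat s$ do not depend on $\bv_0$. Moreover $\beta\neq0$, and $\pd_1\beta=0$ because $\nabla\cdot\bB_0=0$. Regard $\Lambda=\widehat D\ell$ as a function of $(y,\pd_t\bet,\pd_1\bet,J)$. The first equation of \eqref{gp} becomes
\begin{equation}\label{lag}
\Phi(\bet):=\pd_t\Lambda_{\pd_t\bet}+\pd_1\Lambda_{\pd_1\bet}+J(\nabla\bet)^{-\top}\nabla q={\bf 0},\qquad q=\Lambda_J .
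\end{equation}

\begin{lemma}\label{lem:linz}
Let ${\bf G}=\nabla\bet/J$, $\bze={\bf G}\bxi$ and $P\bxi=(\pd_1\bxi,\nabla\cdot\bxi)$. The variation of $J$ in the direction $\bze$ is $\nabla\cdot\bxi$, and
${\bf G}^\top\Phi'(\bet)\bze=-\cD^*(\bA\cD\bxi)$ with $\bA$ smooth and admissible.
\end{lemma}

\begin{proof}
The first claim follows from Piola's identity. Put ${\bf k}=(\nabla\bet)^{-\top}\nabla q$. The variation of the last term of \eqref{lag}, multiplied by ${\bf G}^\top$, is
\[
\nabla(\delta q-\bze\cdot{\bf k})+(\nabla{\bf k})^\top\bze+J^{-1}(\nabla\cdot\bxi)\nabla q .
\]
In the first two terms, move ${\bf G}^\top$ inside the derivatives. We obtain the stated form. The block of $\bA$ on $(\pd_t\bxi,P\bxi)$ is the Hessian of $\Lambda$ in $(\pd_t\bet,\pd_1\bet,J)$, transformed by congruence with ${\rm diag}({\bf G},{\bf G},1)$. It has the required signs by Lemma \ref{lem:ell}.
\end{proof}

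\subsection{An Obstruction on the Grazing Surface}

The next lemma says that a wave concentrated near $y_2=0$ cannot pass the line $y_1=y_2=0$ while vanishing on it. Fix $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ near $0$.

\begin{lemma}\label{lem:obs}
Let $\bA$ be smooth and admissible on $[0,T]\times\overline Q$. There is a smooth ${\bf f}=(f_1,0,f_3)(y_1,y_3)$, compactly supported in $\{0<|y_1|<r,\ |y_3|<r\}$, for which no sequence $\bxi_j\in C^\infty([0,T]\times\overline Q)$ has all of the following properties:
\begin{enumerate}
\item[(a)] $\bxi_j={\bf 0}$ for $t=0$ and for $y_1=y_2=0$;
\item[(b)] $\cD\bxi_j\to{\bf 0}$ in $L^2((0,T)\times Q)$;
\item[(c)] $\cD^*(\bA\cD\bxi_j)\to{\bf 0}$ and $\pd_t\bxi_j|_{t=0}-\chi(jy_2){\bf f}\to{\bf 0}$ uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
We may decrease $T$. Let $\Sigma$ be the face $y_2=0$ of $(0,T)\times Q$. For $\bTh=(\Theta_1,0,\Theta_3)$ on $\Sigma$, use \eqref{flux} with $\bg={\bf 0}$ and eliminate $\nabla\cdot\bxi$ to write
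\begin{equation}\label{split}
\bsi^0\cdot\pd_t\bTh+\bsi^1\cdot\pd_1\bTh+\pi(\pd_1\Theta_1+\pd_3\Theta_3)+\bsi^2\cdot\bTh=\mathfrak b(\bxi,\bTh)+\pi\,\mathfrak p(\bTh).
\end{equation}
Here $\mathfrak b(\bxi,\bTh)=\bA^\flat(\pd_t\bxi,\pd_1\bxi,\bxi)\cdot(\pd_t\bTh,\pd_1\bTh,\bTh)$, and $\mathfrak p(\bTh)$ equals ${\bf c}\cdot\pd_1\bTh$ plus terms in $\pd_t\bTh,\pd_3\bTh,\bTh$, all with smooth coefficients. After formal integration by parts in $\mathfrak b$, denote the coefficient of $(\xi_1,\xi_3)$ by $-\mathcal P\bTh$. By Remark \ref{rem:schur},
\[
\mathcal P={\bf C}_0\pd_t^2+{\bf C}_1\pd_t\pd_1-{\bf C}_2\pd_1^2+\text{lower-order terms in }\pd_t,\pd_1,
\]
where the ${\bf C}_i$ are symmetric $2\times2$ matrices and ${\bf C}_0,{\bf C}_2>0$. This is a symmetric hyperbolic system for $(\bTh,\pd_t\bTh,\pd_1\bTh)$, with $y_3$ as a parameter.

\emph{Step 1: a test function.} Choose a nonzero ${\bf e}\in C_c^\infty((0,T)\times(-r,r);\mathbb R^2)$ with ${\bf c}\cdot{\bf e}=0$ on $y_1=0$. If ${\bf c}\not\equiv{\bf 0}$ there, a cutoff times ${\bf c}^\perp$ will do. Since ${\bf C}_2$ is invertible, Borel's theorem gives a smooth $\bTh'$ on $y_1\ge0$ with Cauchy data $({\bf 0},{\bf e})$ on $y_1=0$, such that $\mathcal P\bTh'$ vanishes there to infinite order. We take $\bTh'$ supported where $y_1\le r/2$ and $(t,y_3)\in{\rm supp}\,{\bf e}$, and extend $\bTh'$ and $\mathcal P\bTh'$ by zero. Add the smooth solution of $\mathcal P\bTh''=-\mathcal P\bTh'$ with zero data at $t=T$.

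The sum $\bTh$ is continuous, is smooth on each side of $y_1=0$, and solves $\mathcal P\bTh={\bf 0}$ on each side. The jump of $\pd_1\bTh$ is ${\bf e}$, so $\mathfrak p(\bTh)$ is Lipschitz. Also $\bTh$ vanishes near $t=T$ and near $|y_3|=r$. For small $T$ it vanishes near $|y_1|=r$, by finite propagation speed.

We claim that $\bTh|_{t=0}\not\equiv{\bf 0}$. Otherwise $\pd_1\bTh={\bf 0}$ at $t=0$ and at $t=T$. Multiplying $\mathcal P\bTh={\bf 0}$ by $\pd_1\bTh$ and integrating in $t$, we then find that
\[
N=\int_0^T\big({\bf C}_0\pd_t\bTh\cdot\pd_t\bTh+{\bf C}_2\pd_1\bTh\cdot\pd_1\bTh\big)\,dt
\]
satisfies $|\pd_1N|\le CN$ for $y_1\ne0$. Since $N=0$ near $y_1=\pm r$, this forces $\bTh\equiv{\bf 0}$, contrary to ${\bf e}\not\equiv{\bf 0}$. We can thus take for ${\bf f}$ a nonnegative cutoff times $\bTh|_{t=0}$, so that
\[
I:=\int_{t=0,\,y_2=0}\bA_0{\bf f}\cdot\bTh\,dy_1dy_3>0 .
\]

\emph{Step 2: two traces.} Suppose that (a)--(c) hold, and drop the index $j$. Then
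\begin{equation}\label{eq3}
\pd_t\bsi^0+\pd_1\bsi^1+\nabla\pi-\bsi^2=o(1)\quad\text{uniformly}.
\end{equation}
The fluxes tend to zero in $L^2$, and $\bsi^0|_{t=0}=\bA_0\pd_t\bxi|_{t=0}$ tends to zero in $L^2(Q)$. Multiply the second component of \eqref{eq3} by $\chi(y_2/r)\mathfrak p(\bTh)$ and integrate by parts over $(0,T)\times Q$. This gives $\int_\Sigma\pi\,\mathfrak p(\bTh)\to0$. Similarly, the identity $\pd_2\xi_2=\nabla\cdot\bxi-\pd_1\xi_1-\pd_3\xi_3$ gives $\int_\Sigma\xi_2\theta\to0$ whenever $\theta,\pd_3\theta\in L^2(\Sigma)$ and $\theta$ vanishes near $|y_3|=r$.

\emph{Step 3.} Multiply \eqref{eq3} by $\bTh$ and integrate over $\Sigma$. Only derivatives tangent to $\Sigma$ occur, and \eqref{split} yields
\[
\int_\Sigma\mathfrak b(\bxi,\bTh)+\int_\Sigma\pi\,\mathfrak p(\bTh)=-I+o(1).
\]
Integrate the first term by parts on each side of $y_1=0$. The boundary terms vanish by (a). Since $\mathcal P\bTh={\bf 0}$, what remains is $\int_\Sigma\xi_2\theta$ for a fixed $\theta$ that is smooth on each side. By Step 2 the left side tends to zero, contradicting $I>0$.
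\end{proof}

\subsection{Generic Nonexistence}

Consider the Fr\'echet space of vector fields ${\bf z}\in C^\infty(\overline\Omega)$ that vanish to infinite order on $\pd\Omega$. Let $\mathcal Z$ be this space in the classical case, and its open subset where $\max|\bv_0+{\bf z}|<1$ in the relativistic case. Replacing $\bv_0$ by $\bv_0+{\bf z}$ does not affect any compatibility condition.

\begin{theorem}\label{thm:non}
Suppose that $\bB_0$ has a bald patch. For all ${\bf z}$ outside a meagre subset of $\mathcal Z$, the problem \eqref{mhd}--\eqref{wall} with data $(D_0,\bv_0+{\bf z},\bB_0,s_0)$ has no solution in $C^\infty([0,T]\times\overline\Omega)$ for any $T>0$.
\end{theorem}

\begin{proof}
Exhaust the state space by compact sets $\mathcal K_n$. Let $F_n$ be the set of ${\bf z}$ for which there is a smooth solution on $[0,1/n]$ with values in $\mathcal K_n$ and $\|\bW\|_{C^{10}}\le n$. It suffices to show that each $F_n$ is nowhere dense. Suppose that $F_n$ is dense in a nonempty open set $\mathcal O$. After changing $\bv_0$, we may assume ${\bf 0}\in F_n\cap\mathcal O$. Let $\bW,\bet$ be the corresponding solution and flow, and put $T=1/n$. Take ${\bf G},\bA$ from Lemma \ref{lem:linz} and ${\bf f}$ from Lemma \ref{lem:obs}.

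Define ${\bf z}_j\circ\kappa=\chi(jy_2)\,{\bf G}|_{t=0}\,{\bf f}$. Since ${\bf f}$ vanishes near $y_1=0$, we have ${\bf z}_j\in C_c^\infty(\Omega)$ for large $j$. Moreover ${\bf z}_j\to{\bf 0}$ in $L^2$. Choose $0<\lambda_j\le1$ with $\lambda_j{\bf z}_j\in\mathcal O$, and then $\widetilde{\bf z}_j\in F_n$ with $\|\widetilde{\bf z}_j/\lambda_j-{\bf z}_j\|_{L^\infty}\le1/j$. Then
\[
\varepsilon_j:=\|\widetilde{\bf z}_j\|_{L^2}=o(\lambda_j).
\]
Let $\bW_j,\bet_j,J_j$ correspond to $\widetilde{\bf z}_j$, and put $\bze_j=\bet_j-\bet$. By \eqref{stab}, $\bW_j-\bW=O(\varepsilon_j)$ in $L^2$. The velocities are uniformly Lipschitz and the Jacobians are bounded below. Hence Gronwall's inequality gives $\bze_j=O(\varepsilon_j)$, and then $\bW_j\circ\bet_j-\bW\circ\bet=O(\varepsilon_j)$, in $L^2((0,T)\times Q)$. Since $\pd_t\bet$, $\pd_1\bet$ and $J$ are smooth functions of $y$ and $\bW\circ\bet$,
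\[
\|(\bze_j,\pd_t\bze_j,\pd_1\bze_j,J_j-J)\|_{L^2}\le C\varepsilon_j .
\]
On the four-dimensional box $(0,T)\times Q$ we also have
\[
\|\bze_j\|_{C^2}^2\le C\|\bze_j\|_{H^5}^2\le C\|\bze_j\|_{L^2}\|\bze_j\|_{H^{10}}\le C\varepsilon_j .
\]
Both flows solve the same equation \eqref{lag}. By Taylor's formula, $\Phi'(\bet)\bze_j$ and $J_j-J-\nabla\cdot({\bf G}^{-1}\bze_j)$ are uniformly $O(\varepsilon_j)$. Both flows equal $\kappa$ at $t=0$ and on $y_1=y_2=0$. Therefore $\bxi_j={\bf G}^{-1}\bze_j/\lambda_j$ satisfies (a)--(c) of Lemma \ref{lem:obs}, which is impossible.
\end{proof}

\section{Linear Estimates Across Grazing Field Lines in Two Dimensions}\label{sec:lin}

We now look for the solution that replaces the smooth one. Let $\mathbb T=\mathbb R/L\mathbb Z$ and $\Omega=(\mathbb T^2\setminus K)\times\mathbb T$. All functions are independent of $x_3$, but $\bv$ and $\bB$ keep three components. The data are restrictions of smooth functions on $\mathbb T^2$ with $D_0>0$, and we make the following assumption.
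\begin{itemize}
\item[(G)] At $t=0$ we have $B_1>0$ and $(B_1,B_2)=(\pd_{x_2}\psi_0,-\pd_{x_1}\psi_0)$, where $\psi_0-bx_2$ is periodic for some $b>0$. In the coordinates $y=(x_1,\psi_0)$, the set $K$ is a smoothly bounded closed topological disk inside an open period cell. The function $y_2$ has exactly two critical points on $\pd K$, and both are nondegenerate.
\end{itemize}
For example, (G) holds for $\bB_0=b{\bf e}_1$ and any convex $K$ with positive curvature inside a period cell. The two critical points are bald patches. Let $\psi_\pm$ be the critical values, and let $O$ be the image of $\mathbb T^2\setminus K$ in the $y$-torus. The field lines are $y_2={\rm const}$. The \emph{separatrices} $y_2=\psi_\pm$ divide the closed lines from those with both ends on the wall. The lengths of all lines are bounded below.

\subsection{Flux Coordinates}

We keep $x_1$ and the transported flux function as coordinates $y=(y_1,y_2)$, and describe the flow by potentials $\bph=(\phi_1,\phi_2,\phi_3)(t,y)$. Put
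\[
\mu=\pd_1\phi_1,\qquad H=\pd_2\phi_2,\qquad {\bf t}=(1,\pd_1\phi_2,\pd_1\phi_3).
\]
At the point $(x_1,x_2)=(y_1,\phi_2)$ we set
\begin{equation}\label{pot}
D=\frac\mu H,\qquad \bB=\frac{\bf t}H,\qquad \bv=(0,\pd_t\phi_2,\pd_t\phi_3)-\frac{\pd_t\phi_1}\mu\,{\bf t},\qquad s=\widehat s(\phi_1,y_2).
\end{equation}
The initial potentials, computed from the data, are
\[
\phi_1^0=\int_0^{y_1}\frac D{B_1}\,dy_1,\qquad \phi_2^0=x_2,\qquad \phi_3^0=\int_0^{y_1}\frac{B_3}{B_1}\,dy_1,
\]
and $\widehat s$ is now defined by $\widehat s(\phi_1^0,y_2)=s_0$. The unknown $\bxi=\bph-\bph^0$ is single-valued on $O$. It vanishes on $\pd O$, which gives $\bv={\bf 0}$ on the wall. From now on $P\bxi=(\pd_1\bxi,\pd_2\xi_2)$. The density
\[
\cL=\mu\,\ell(\bv,{\bf t}/\mu,H/\mu,s)
\]
is a smooth function of $(y,\cD\bxi)$. We write $\cL'[\bxi]$ and $\cL''[\bxi]$ for its gradient and Hessian in $\cD\bxi$. Neither $\pd_2\xi_1$ nor $\pd_2\xi_3$ appears, so field lines are free to slide past each other.

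We call a state \emph{subcritical} if $\cL''$ is admissible there. The block on $\pd_t\bxi$ is always positive, because $\bv$ is an invertible linear function of $\pd_t\bph$. If $v_1=0$, then $\pd_t\phi_1=0$ and $\bv$ does not depend on $P\bxi$. By Lemma \ref{lem:ell}, the Hessian of $\mu\,\ell(\bv,{\bf t}/\mu,H/\mu,s)$ in $(\mu,{\bf t},H)\in\mathbb R^5$ is then nonpositive, and its kernel is the radial direction. That direction is excluded because the first entry of ${\bf t}$ is fixed. Hence all states with sufficiently small $|v_1|$ are subcritical.

\begin{lemma}\label{lem:weak}
Let $\bxi(t)\in\cV$, $\pd_t\cD\bxi\in L^\infty$ and $\pd_1\cD\bxi\in L^2$. Suppose that $(y,\cD\bxi)$ stays in a compact set on which $\mu,H>0$ and $\cL$ is smooth. Then \eqref{pot} is a weak solution of \eqref{mhd} if and only if
\begin{equation}\label{EL}
\cD^*\cL'[\bxi]={\bf 0}.
\end{equation}
It also satisfies $\pd_t(Ds)+\nabla\cdot(Ds\bv)=0$.
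\end{lemma}

\begin{proof}
Extend $\xi_2$ by zero. Since $H$ is bounded below, $y\mapsto(y_1,\phi_2)$ is a bi-Lipschitz map between the tori. It agrees with the initial map outside $O$, so it takes $O$ onto $\mathbb T^2\setminus K$. A conservation law with density $U$ and flux $(F_1,F_2)$ becomes
\[
\pd_t(HU)+\pd_1(HF_1)+\pd_2(F_2-F_1\pd_1\phi_2-U\pd_t\phi_2)=0 .
\]
The laws for $D$, $Ds$ and $\bB$, and the divergence constraint, then hold identically by \eqref{pot}. For $i=2,3$, Lemma \ref{lem:ell} gives
\begin{gather*}
\cL_{\pd_t\phi_i}=Hm_i,\qquad \cL_{\pd_1\phi_i}=Hv_1m_i-h_i,\qquad \cL_H=q,\\
\mu\cL_{\pd_t\phi_1}=-H{\bf m}\cdot{\bf t},\qquad \mu\cL_{\pd_1\phi_1}=\cL-(Hv_1{\bf m}-\bh)\cdot{\bf t}-qH .
\end{gather*}
Thus the last two components of \eqref{EL} are the laws for $m_2$ and $m_3$. They imply $\pd_2q\in L^2$. For $\pd\in\{\pd_1,\pd_t\}$ the chain rule now gives
\[
\pd_t(\cL_{\pd_t\bph}\cdot\pd\bph)+\pd_1(\cL_{\pd_1\bph}\cdot\pd\bph)+\pd_2(q\,\pd\phi_2)-\pd\cL=-\pd\bph\cdot\cD^*\cL'[\bxi].
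\]
For $\pd=\pd_1$ and $\pd=\pd_t$ the left side equals, respectively,
\begin{gather*}
-\pd_t(Hm_1)-\pd_1(Hv_1m_1-h_1+Hq)+\pd_2(q\,\pd_1\phi_2),\\
\pd_t(HE)+\pd_1\big(H(E+q)v_1-\bv\cdot\bh\big)+\pd_2(q\,\pd_t\phi_2).
\end{gather*}
These are the laws for $m_1$ and $E$. Since $\pd_1\phi_1\ne0$, the equivalence follows.
\end{proof}

\subsection{Function Spaces}

Let $Y^2(y_2)$ be smooth and periodic, with simple zeros at $\psi_\pm$ and no other zeros. Let $(n_1,n_2)$ be the outer normal of $O$, and $\varsigma$ the arclength on $\pd O$ in the direction $(-n_2,n_1)$. At a bald patch, $n_1$ vanishes to first order in $\varsigma$ and $Y^2$ to second order. Hence $Y^1=-Y^2n_2/n_1$ is smooth on $\pd O$, and we extend it smoothly. The field $Y=Y^1\pd_1+Y^2\pd_2$ satisfies
\begin{equation}\label{Y}
Y=c\,n_1\pd_\varsigma\ \text{ on }\pd O,\qquad \cD Y\bxi=(Y+{\bf C})\cD\bxi,
\end{equation}
with a smooth nonvanishing function $c$ and a smooth matrix ${\bf C}$. The second identity holds because $\pd_1Y^2=0$. The flow of $Y$ maps field lines to field lines and preserves $O$ and $\cV$.

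We use the Banach spaces
\[
\cC_4=\{u\in L^\infty(O):\pd_1u\in L^4\},\qquad \cC_{4/3}=\{u\in L^2_{y_2}L^\infty_{y_1}:\pd_1u\in L^{4/3}\}.
\]
Their elements have traces at the ends of almost every field line. For $\nu\in\{4/3,4\}$, set
\[
\cG_\nu=\{u\in\cC_\nu:\ n_1u|_{\pd O}\in W^{1-1/\nu,\nu}(\pd O)\}.
\]

\begin{lemma}\label{lem:sp}
For $\nu\in\{4/3,4\}$, multiplication maps $\cC_4\times\cC_\nu$ boundedly into $\cC_\nu$, and $W^{1,\nu}\subset\cC_\nu\cap L^4\cap L^\infty_{y_2}L^2_{y_1}$. Moreover,
\[
\|u\|_{\cG_\nu}\le C\|(u,Yu)\|_{\cC_\nu},\qquad \|au\|_{\cG_\nu}\le C\|(a,Ya)\|_{\cC_4}\|u\|_{W^{1,\nu}} .
\]
\end{lemma}

\begin{proof}
The product estimate is H\"older's inequality. Sobolev's inequality gives $W^{1,4}\subset L^\infty$ and $W^{1,4/3}\subset L^4$. Thus $\nabla(u^2)\in L^1$ for $u\in W^{1,4/3}$, which after extension to the torus controls both mixed norms.

Traces commute with the flow of $Y$, so $\pd_\varsigma(n_1u)=c^{-1}Yu+u\,\pd_\varsigma n_1$ away from the bald patches. If $u,Yu\in\cC_4$, then $n_1u$ is Lipschitz on $\pd O$. This proves the first inequality for $\nu=4$ and the second for both exponents.

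If $u,Yu\in\cC_{4/3}$, then $\int_{\pd O}|n_1|(|u|^2+|Yu|^2)\,d\varsigma<\infty$. Near a bald patch $\varsigma=0$, the function $w=n_1u$ therefore satisfies
\[
\int\big(|\varsigma|^{-1}|w|^2+|\varsigma||\pd_\varsigma w|^2\big)\,d\varsigma<\infty .
\]
Its extension $w(\varsigma)\chi({\rm dist}(y,\pd O)/|\varsigma|)$ lies in $H^1$. Hence $w\in H^{1/2}(\pd O)\subset W^{1/4,4/3}(\pd O)$.
\end{proof}

Put $Z^\alpha=\pd_t^{\alpha_1}Y^{\alpha_2}$ and
\[
|u|_k=\sum_{|\alpha|\le k}\sup_{t\le T}\|Z^\alpha u(t)\|_{\cC_4}.
\]
Let $\cX$ be the space of functions on $(-\infty,T]\times O$ that vanish for $t\le0$ and have all these norms finite. Take a Schwartz function $\varrho$ supported in $[0,\infty)$, with integral one and all higher moments zero. For $\theta\ge1$ set $\varrho_\theta(\lambda)=\theta\varrho(\theta\lambda)\chi(\lambda)$ and
\[
R_\theta u(t,y)=\iint\varrho_\theta(\lambda)\varrho_\theta(\lambda')\,u(t-\lambda,e^{-\lambda'Y}y)\,d\lambda\,d\lambda'.
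\]
The two flows commute with $Z^\alpha$ and are bounded for $|\cdot|_0$. Integration by parts and Taylor's formula give
\begin{equation}\label{sm}
|R_\theta u|_{k+j}\le C\theta^j|u|_k,\qquad |u-R_\theta u|_k\le C\theta^{-j}|u|_{k+j}.
\end{equation}
By \eqref{Y}, the same holds for the norms $\|\bxi\|_k:=|\cD\bxi|_k$ on functions with values in $\cV$. Optimizing in $\theta$ shows that both families of norms are log-convex in $k$, up to constants. With the chain rule, this gives $|F(t,y,u)|_k\le C_k(1+|u|_k)$ on $[0,T]$, for smooth $F$ and small $|u|_0$.

\subsection{An Elliptic Estimate}

For a symmetric positive definite $2\times2$ matrix $\mathsf a$, let ${\bf M}(\mathsf a)$ be the matrix for which $(\sigma,\pi)=-\mathsf a\nabla u$ is equivalent to $(\pd_2u,\sigma)={\bf M}(\mathsf a)(\pd_1u,\pi)$. Consider $u\in H_0^1(O)$ and $\sigma,\pi\in L^2(O)$ satisfying
\begin{equation}\label{ell}
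\pd_1\sigma+\pd_2\pi=f,\qquad(\pd_2u,\sigma)={\bf M}\bV+{\bf N},\qquad\bV:=(\pd_1u,\pi).
\end{equation}

\begin{lemma}\label{lem:ellip}
Let $\mathsf a_0$ be smooth, symmetric and positive definite on $\overline O$, and put ${\bf M}'={\bf M}-{\bf M}(\mathsf a_0)$. If $\|({\bf M}',Y{\bf M}')\|_{\cC_4}$ is small enough, then every solution of \eqref{ell} satisfies
\[
\|\bV\|_{W^{1,\nu}}\le C\big(\|{\bf N}\|_{\cG_\nu}+\|f\|_{L^\nu}\big),\qquad\nu\in\{4/3,4\}.
\]
\end{lemma}

\begin{proof}
First let ${\bf M}'={\bf 0}$. With $\widetilde\bV=(\pd_1u,\pd_2u-N_1)$, the algebraic relation says $(\sigma-N_2,\pi)=-\mathsf a_0\widetilde\bV$. So \eqref{ell} is a coercive Dirichlet problem for $u$. Its solution operator $\bV=\mathcal S({\bf N},f)$ is bounded from $L^2\times L^\nu$ to $L^2$. Furthermore,
\[
\nabla\cdot(\mathsf a_0\widetilde\bV)=\pd_1N_2-f,\qquad \pd_1\widetilde V_2-\pd_2\widetilde V_1=-\pd_1N_1,\qquad \widetilde\bV\cdot(-n_2,n_1)=-n_1N_1\ \text{ on }\pd O .
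\]
The boundary identity follows from $u\in H_0^1$ and integration along field lines. We now use the standard div--curl estimate for smooth coefficients and a smooth boundary (see \cite{ADN}): an $L^2$ field with this divergence and curl in $L^\nu$, and with tangential trace in $W^{1-1/\nu,\nu}$, belongs to $W^{1,\nu}$, and its norm is bounded by these quantities and its $L^2$ norm. Since $\bV=(\widetilde V_1,-(\mathsf a_0\widetilde\bV)_2)$, the operator $\mathcal S$ is bounded from $\cG_\nu\times L^\nu$ to $W^{1,\nu}$.

In general, $\bV$ is a fixed point of $\bV\mapsto\mathcal S({\bf M}'\bV+{\bf N},f)$. By Lemma \ref{lem:sp}, this map is a contraction both in $L^2$ and in $W^{1,\nu}\subset L^2$. The two fixed points coincide, and the estimate follows.
\end{proof}

\subsection{The Tame Estimate}

\begin{theorem}\label{thm:tame}
Let $\bA^a$ be smooth and admissible on $[0,T]\times\overline O$. There are $\delta>0$ and an integer $k_0\ge1$ with the following property. If $\bA=\bA^a+\bA'$ with $\bA'\in\cX$ and $|\bA'|_1\le\delta$, and if $\bg\in\cX$, then \eqref{lin} has a unique solution with values in $\cV$ and $\cD\bxi\in\cX$. It satisfies
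\begin{equation}\label{tame}
\|\bxi\|_k\le C_k\big(|\bg|_{k+k_0}+|\bA'|_{k+k_0}|\bg|_0\big),\qquad k\ge0 .
\end{equation}
\end{theorem}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:en}. Put $a_k=1+|\bA'|_{k+1}$ and $\mathcal N_k=|\bg|_k+a_k|\bg|_0$. Since $a_0\le2$, log-convexity gives
\begin{equation}\label{aN}
a_j\mathcal N_k\le C\mathcal N_{j+k}.
\end{equation}
Call a function \emph{tame in} a space $\mathcal E$ if there is a fixed $k'$ such that, for every $k$, its $Z$-derivatives of order at most $k$ are bounded in $L^\infty_t\mathcal E$ by $C_k\mathcal N_{k+k'}$. Tameness is preserved by $\pd_t$ and $Y$. If $\cC_4$ acts on $\mathcal E$ by multiplication, then by \eqref{aN} it is also preserved under multiplication by smooth functions of $\bA$. We must show that $\cD\bxi$ is tame in $\cC_4$.

\emph{Step 1: $\cD\bxi$ is tame in $L^2$.} Galerkin's method, with the estimate of Lemma \ref{lem:en} applied to all time derivatives, gives a solution in $C^\infty((-\infty,T];\cV)$ that vanishes for $t\le0$. Replacing the test function by its $Y$-derivative and using \eqref{Y}, we obtain
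\[
\cD^*(\bA\cD Z^\alpha\bxi+\bg_\alpha)={\bf 0}.
\]
For $|\alpha|=k$, the source $\bg_\alpha$ is a combination, with smooth coefficients, of the entries of
\[
Z^\beta\bg\quad(|\beta|\le k),\qquad Z^{\beta'}\!\bA\otimes Z^\beta\cD\bxi\quad(|\beta'|+|\beta|\le k,\ |\beta|<k).
\]
That $Z^\alpha\bxi$ is smooth in time with values in $\cV$ follows by induction on $\alpha_2$, applying Lemma \ref{lem:en} to difference quotients along the flow of $Y$.

We claim that $\|Z^\alpha\cD\bxi\|_{L^\infty_tL^2}\le C\mathcal N_{k+1}$. Apply Lemma \ref{lem:en} for all $|\alpha|\le k$. The terms of $\pd_t\bg_\alpha$ with at most one derivative on $\bA$ have at most $k$ derivatives on $\cD\bxi$, and Gronwall's inequality absorbs them. A term with $j\ge2$ derivatives on $\bA$ is bounded, by induction on $k$ and \eqref{aN}, by $Ca_{j-1}\mathcal N_{k+2-j}\le C\mathcal N_{k+1}$. This proves the claim.

\emph{Step 2: splitting the unknowns.} In the notation \eqref{flux}, the equation is
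\[
\pd_t\bsi^0+\pd_1\bsi^1+(\pd_2\pi){\bf e}_2=\bsi^2 .
\]
Set
\[
u=\xi_2,\qquad{\bf w}=(\xi_1,\xi_3),\qquad\bV=(\pd_1u,\pi),\qquad{\bf r}=(\sigma^1_1,\sigma^1_3,\pd_t\bxi,\bxi).
\]
The block of $\bA$ on $(\pd_1{\bf w},\pd_2u)$ is negative definite. Hence $\cD\bxi$ is a linear function of $({\bf r},\bV,\bg)$ whose coefficients are smooth functions of $\bA$.

Eliminating only $\pd_1{\bf w}$ gives $(\sigma^1_2,\pi)=-\mathsf a\nabla u$ plus terms linear in $({\bf r},\bg)$, where $\mathsf a>0$ is a Schur complement of $-\bA_P$. Thus \eqref{ell} holds with
\[
\sigma=\sigma^1_2,\qquad f=\sigma^2_2-\pd_t\sigma^0_2,\qquad{\bf M}={\bf M}(\mathsf a),\qquad{\bf N}\text{ linear in }({\bf r},\bg).
\]
For small $\delta$, Lemma \ref{lem:ellip} applies uniformly in $t$, with $\mathsf a_0$ computed from $\bA^a$. Finally, the first and third equations express $\pd_1{\bf r}$ through $\cD\bxi$, $\bsi^2$, $\pd_t\cD\bxi$ and $\pd_t\bsi^0$.

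\emph{Step 3: if ${\bf r}$ is tame in $\cC_\nu$ and $f$ is tame in $L^\nu$, then $\bV$ is tame in $W^{1,\nu}$.} By Lemma \ref{lem:sp}, ${\bf N}$ is tame in $\cG_\nu$. Direct differentiation shows that
\[
Yu,\qquad(Y+\pd_2Y^2)\sigma-(\pd_2Y^1)\pi,\qquad(Y+\pd_1Y^1)\pi
\]
again solve \eqref{ell} with the same ${\bf M}$. Here $\bV$ is replaced by $(Y+\pd_1Y^1)\bV$, $f$ by $(Y+\nabla\cdot Y)f$, and ${\bf N}$ by
\[
(Y+\pd_2Y^2){\bf N}+\big(Y{\bf M}+(\pd_2Y^2-\pd_1Y^1){\bf M}+\pd_2Y^1\,{\rm diag}(1,-1)\big)\bV .
\]
Time derivatives are simpler. After $k$ differentiations, the new ${\bf N}$ consists of derivatives of ${\bf N}$ and of terms with $i<k$ derivatives on $\bV$ and $j\le k-i$ derivatives on ${\bf M}$. By Lemma \ref{lem:sp}, such a term is bounded in $\cG_\nu$ by $Ca_j\sum_{|\beta|\le i}\|Z^\beta\bV\|_{W^{1,\nu}}$. Lemma \ref{lem:ellip}, induction on $k$ and \eqref{aN} prove the assertion.

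\emph{Step 4: estimates on each field line.} By Steps 1 and 2, ${\bf r}$, $\pd_1{\bf r}$ and $f$ are tame in $L^2$. The lengths of the lines are bounded below, so ${\bf r}$ is tame in $\cC_{4/3}$. By Step 3, $\bV$ is tame in $W^{1,4/3}$. Since $u$ is tame in $H^1$, the functions $\bV$, $u$ and $\pd_tu$ are tame in $L^\infty_{y_2}L^2_{y_1}$.

Now eliminate $\pd_2u$ in favor of $\pi$. By Remark \ref{rem:schur}, ${\bf w}$ solves a system \eqref{lin} with $P=\pd_1$, an admissible matrix, and a source that is linear in $(\bV,\pd_tu,u,\bg)$. This system can be differentiated as in Step 1. By Fubini's theorem, the differentiated systems hold on almost every field line, with Dirichlet or periodic conditions and with the regularity required in Lemma \ref{lem:en}. The induction of Step 1, carried out on each line, has constants independent of $y_2$. Hence $(\pd_t{\bf w},\pd_1{\bf w},{\bf w})$, and with it all of $\cD\bxi$, is tame in $L^\infty_{y_2}L^2_{y_1}$.

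\emph{Step 5.} It follows that ${\bf r}$ and $\pd_1{\bf r}$ are tame in $L^\infty_{y_2}L^2_{y_1}$, so ${\bf r}$ is tame in $L^\infty$. Since $\bV$ is tame in $L^4$, so are $\cD\bxi$, $\pd_1{\bf r}$ and $f$. Thus ${\bf r}$ is tame in $\cC_4$. Step 3 with $\nu=4$ shows that $\bV$ is tame in $W^{1,4}\subset\cC_4$. Therefore $\cD\bxi$ is tame in $\cC_4$, which is \eqref{tame}.
\end{proof}

\section{Formation of Current Sheets in Two Dimensions}\label{sec:sheet}

\subsection{The Nonlinear Problem}

\begin{lemma}\label{lem:nm}
Let $\bxi_j^a\to\bxi^a$ and $\bg_j\to{\bf 0}$ in $C^\infty([0,T]\times\overline O)$. Suppose that $\bxi^a$ is subcritical at every point and that each $\bg_j$ vanishes to infinite order at $t=0$. For large $j$ there is $\bze_j$, with values in $\cV$ and $\cD\bze_j\in\cX$, such that
\[
\cD^*\big(\cL'[\bxi_j^a+\bze_j]-\cL'[\bxi_j^a]+\bg_j\big)={\bf 0},\qquad\|\bze_j\|_k\to0\ \text{ for every }k .
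\]
\end{lemma}

\begin{proof}
Fix a large $j$, and write ${\bf F}(\bze)$ for the expression in parentheses. We use Theorem \ref{thm:tame} with $\bA^a=\cL''[\bxi_j^a]$. Its constants are uniform in $j$, since these matrices converge in $C^\infty$. Let $\theta_0\ge2$, $\theta_{n+1}=\theta_n^{5/4}$ and $\bze^0={\bf 0}$. Define $\bm\vartheta^n$ and $\bze^{n+1}$ by
\[
\bA^n=\cL''[\bxi_j^a+\bze^n],\qquad\cD^*\big(\bA^n\cD\bm\vartheta^n+{\bf F}(\bze^n)\big)={\bf 0},\qquad\bze^{n+1}=\bze^n+R_{\theta_n}\bm\vartheta^n .
\]
As long as $\|\bze^n\|_{k_0}$ stays small, \eqref{tame} and \eqref{sm} give
\[
\|\bm\vartheta^n\|_k\le C_k(1+\|\bze^n\|_{k+k_0}),\qquad1+\|\bze^{n+1}\|_{k+k_0}\le C_k\theta_n^{k_0}(1+\|\bze^n\|_{k+k_0}).
\]
Since $\prod_{i<n}\theta_i\le\theta_n^4$, we obtain $\|\bm\vartheta^n\|_k\le C_k\theta_n^{4k_0+1}$, with $C_k$ independent of $n$ and $\theta_0$.

Put $\bg^0=\bg_j$ and $\bg^{n+1}={\bf F}(\bze^{n+1})-{\bf F}(\bze^n)-\bA^n\cD\bm\vartheta^n$, so that $\cD^*\bg^n=\cD^*{\bf F}(\bze^n)$. Suppose $|\bg^n|_{k_0}\le\theta_n^{-4}$. Using $\bg^n$ as the source in \eqref{tame} gives $\|\bm\vartheta^n\|_0\le C\theta_n^{-4}$. Interpolation with the previous bound gives $\|\bm\vartheta^n\|_k\le C_k\theta_n^{-3}$ for every $k$. By Taylor's formula and \eqref{sm},
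\[
|\bg^{n+1}|_{k_0}\le C\|R_{\theta_n}\bm\vartheta^n\|_{k_0}^2+C\|(1-R_{\theta_n})\bm\vartheta^n\|_{k_0}\le C\theta_n^{-6}\le\theta_{n+1}^{-4}
\]
if $\theta_0$ is large. We also have $\|\bze^{n+1}\|_k\le C_k\theta_0^{-3}$, so the smallness is maintained. The iteration therefore converges in every norm to a solution, provided that $|\bg_j|_{k_0}\le\theta_0^{-4}$. As $j\to\infty$ we may let $\theta_0\to\infty$.
\end{proof}

\begin{theorem}\label{thm:ex}
Let the data be smooth, independent of $x_3$, compatible and subcritical, and let {\rm(G)} hold. For some $T>0$, the problem \eqref{mhd}--\eqref{wall} has a bounded weak solution on $[0,T]$ of the form \eqref{pot}, with the following properties.
\begin{enumerate}
\item It conserves entropy. It is $C^\infty$ up to the wall away from the separatrices $\Sigma_\pm(t)=\{x_2=\phi_2(t,x_1,\psi_\pm)\}$, which are $C^1$ curves through the bald patches.
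\item It has limits on $\Sigma_\pm(t)$ from each side, away from the bald patches. The magnetic field is tangent to $\Sigma_\pm(t)$, no mass crosses them, and $q$ is continuous.
\item It is unique among solutions of \eqref{EL} with values in $\cV$ and with $\cD\bxi,\pd_t\cD\bxi\in L^\infty$. Every Lipschitz solution of \eqref{mhd}--\eqref{wall} with the same data coincides with it on their common time interval.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Potentials of regular solutions.} A Lipschitz solution is independent of $x_3$ by \eqref{stab}. It has $\bv={\bf 0}$ on the wall, because $\bB\cdot\bn\ne0$ on a dense subset. Solve $\mathfrak d\psi=\mathfrak d\phi_1=0$ and $\mathfrak d\phi_3=v_3$ with the initial values above. By \eqref{gp}, the flow transports the measure $D\,dx$ and the vector field $\bB/D$. Hence the relations
\[
(B_1,B_2)=(\pd_{x_2}\psi,-\pd_{x_1}\psi),\qquad\bB\cdot\nabla\phi_1=D,\qquad\bB\cdot\nabla\phi_3=B_3
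\]
persist, and $\psi,\phi_1,\phi_3$ do not change on the wall. As long as $B_1>0$, the solution thus has the form \eqref{pot}, with $\cD\bxi$ Lipschitz and $\bxi={\bf 0}$ on $\pd O$.

\emph{Existence.} The same computation applies to the formal solution, so compatibility and Borel's theorem give a smooth $\bxi^a$ that takes the initial data, vanishes on $\pd O$, and for which $\cD^*\cL'[\bxi^a]$ vanishes to infinite order at $t=0$. It is subcritical on some time interval. Apply Lemma \ref{lem:nm} there with
\[
\bxi_j^a=\bxi^a,\qquad\bg_j=\big({\bf 0},{\bf 0},0,\chi(jt)\,\cD^*\cL'[\bxi^a]\big).
\]
For large $j$, the function $\bxi=\bxi^a+\bze_j$ solves \eqref{EL} on an interval $[0,T]$ on which $\chi(jt)=1$. By Lemma \ref{lem:weak} it defines a weak solution that conserves entropy.

\emph{Smoothness.} Away from the separatrices, $Y$ and $\pd_1$ are independent. Choose local coordinates $(\lambda,\omega)$ with $Y=\pd_\lambda$, so that $\pd_1\omega\ne0$. Then $\bxi$, $\pd_\omega\bxi$ and all their derivatives in $(t,\lambda)$ are locally in $W^{1,4}$. The coefficient of $\pd_\omega^2\bxi$ in \eqref{EL} is invertible, because the spatial block of $\cL''$ is definite and $\bxi\mapsto(\bxi\,\pd_1\omega,\xi_2\,\pd_2\omega)$ is injective. Solving for $\pd_\omega^2\bxi$ and differentiating repeatedly gives smoothness. This holds up to the wall, which is a level set of $\omega$.

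\emph{One-sided limits.} We have $\pd_2\pd_1\phi_2=\pd_1H\in L^4$, and the second component of \eqref{EL} gives $\pd_2q\in L^4$. Thus $q$, $\pd_1\phi_2$, $\pd_t\phi_2$ and their time derivatives are bounded in $W^{1,4}(O)$, and hence are continuous on $[0,T]\times\overline O$. In particular $\Sigma_\pm(t)$ are $C^1$ curves.

Since $\cL_{HH}<0$, we can solve $\cL_H=q$ for $H$ and form $\mathcal R=\cL-qH$. On each field line, ${\bf w}=(\xi_1,\xi_3)$ satisfies
\begin{equation}\label{line}
\pd_t\mathcal R_{\pd_t{\bf w}}+\pd_1\mathcal R_{\pd_1{\bf w}}=\mathcal R_{\bf w},
\end{equation}
with the continuous functions $q,\pd_1\phi_2,\pd_t\phi_2$ as parameters. The Hessian of $\mathcal R$ in $(\pd_t{\bf w},\pd_1{\bf w},{\bf w})$ is admissible by Remark \ref{rem:schur}. For large $j$, all arguments lie in a small ball around those of $\bxi^a$ on which this remains true.

By \eqref{line}, the functions ${\bf w}$, $\pd_t{\bf w}$ and $\mathcal R_{\pd_1{\bf w}}$ are Lipschitz in $(t,y_1)$, uniformly in $y_2$. Hence $\pd_1{\bf w}$ is equicontinuous in $(t,y_1)$. Let $y_2\to\psi_\pm$ from one side. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^1$ to a solution of \eqref{line} on the separatrix, whose first derivatives are Lipschitz in time. On the side of the closed lines it is periodic. On the other side it satisfies Dirichlet conditions at the bald patch. The difference of two such limits solves \eqref{lin} with $\bg={\bf 0}$, zero initial data, and an averaged Hessian as $\bA$. By Lemma \ref{lem:en} the limit is unique. So $\cD\bxi$ has one-sided limits, and the rest of assertion 2 follows from \eqref{pot}.

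\emph{Uniqueness.} Suppose that a second solution agrees with $\bxi$ up to some time. For a short time afterwards, the two values of $\cD\bxi$ are uniformly close. The average of $\cL''$ on the segment between them is then admissible, and Lemma \ref{lem:en} shows that they still agree. Lipschitz solutions are covered by the first paragraph and Lemma \ref{lem:weak}.
\end{proof}

\subsection{Strength of the Sheet}

Consider a uniform state at rest with $\bB=b{\bf e}_1$, and let $K$ satisfy (G). The Alfv\'en speed is given by $c_A^2=b^2/\rho$ in the classical case, and by $c_A^2=b^2/(e+p+b^2)$ in the relativistic case. Let $x^*$ be one of the two bald patches. On its separatrix, let $[\,\cdot\,]$ denote the limit from the closed field lines minus the limit from the lines tied to the wall. We regard it as a function of $t$ and of $x_1$, with $|x_1-x_1^*|<L/2$.

\begin{theorem}\label{thm:sheet}
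Let ${\bf z}\in C_c^\infty(\mathbb T^2\setminus K;\mathbb R^3)$ and $0<T\le L/(2c_A)$. Give the uniform state the initial velocity $\varepsilon{\bf z}$, keeping $D,\bB,s$ fixed. For small $\varepsilon>0$, the solution of Theorem \ref{thm:ex} exists on $[0,T]$ and is $C^\infty$ on an initial time interval. Define
\[
F(t)=\tfrac12\big(z_3(x^*+c_At\,{\bf e}_1)+z_3(x^*-c_At\,{\bf e}_1)\big)\ \text{ for }t>0,\qquad F(t)=0\ \text{ for }t\le0 .
\]
Then, as $\varepsilon\to0$,
\begin{equation}\label{jump}
\begin{aligned}
[v_3]&=\varepsilon F\Big(t-\frac{|x_1-x_1^*|}{c_A}\Big)+o(\varepsilon),\\
[B_3]&=-\varepsilon\,\frac b{c_A}\,{\rm sign}(x_1-x_1^*)\,F\Big(t-\frac{|x_1-x_1^*|}{c_A}\Big)+o(\varepsilon)
\end{aligned}
\end{equation}
in $L^\infty_tL^2_{x_1}$. In particular, if $F\not\equiv0$ on $[0,T]$ and $\varepsilon$ is small, then the solution carries a nontrivial current-vortex sheet at time $T$, and no Lipschitz solution with these data exists on $[0,T]$.
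\end{theorem}

\begin{proof}
The domain $O$ and the density $\cL$ do not depend on $\varepsilon$, and $\bxi={\bf 0}$ solves \eqref{EL}. The Taylor coefficients in $t$ of the formal solution are supported in the image of ${\rm supp}\,{\bf z}$ and are $O(\varepsilon)$ in every $C^k$. A Borel sum with cutoffs independent of $\varepsilon$ gives $\bxi_\varepsilon^a\to{\bf 0}$ in $C^\infty([0,T]\times\overline O)$. Apply Lemma \ref{lem:nm} along any sequence $\varepsilon\to0$, with $\bg_\varepsilon=({\bf 0},{\bf 0},0,\cD^*\cL'[\bxi_\varepsilon^a])$. We obtain a solution on $[0,T]$ for which $\cD\bxi$ and $\pd_t\cD\bxi$ tend to zero uniformly. The proof of Theorem \ref{thm:ex} applies to it without change.

The Cauchy problem for \eqref{gp} on $\mathbb T^2$ has a local smooth solution, since the system is symmetric hyperbolic \cite{Kato}. It has $\nabla\cdot\bB=0$, because $\mathfrak d(\tau\,\nabla\cdot\bB)=0$. By finite propagation speed it equals the uniform state near $K$ for a short time. During that time it satisfies \eqref{wall}, so it coincides with our solution.

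Here $\phi_3^0=0$. The density $\cL$ does not depend on $\xi_3$ and is even in the pair $(\pd_t\xi_3,\pd_1\xi_3)$. Hence
\[
(\cL_{\pd_t\xi_3},\cL_{\pd_1\xi_3})={\bf C}_\varepsilon(\pd_t\xi_3,\pd_1\xi_3),
\]
where ${\bf C}_\varepsilon$ is an average of $2\times2$ Hessians and so is symmetric. Uniformly as $\varepsilon\to0$,
\[
{\bf C}_\varepsilon\to{\bf C}_*:={\rm diag}(b/c_A^2,-b),\qquad\pd_t{\bf C}_\varepsilon\to{\bf 0}.
\]
On each side of the separatrix, let $X$ solve $\pd_t^2X=c_A^2\pd_1^2X$ with $X=0$ and $\pd_tX=z_3$ at $t=0$. We impose periodicity on the side of the closed lines, and $X=0$ at $x_1^*$ on the other side. The difference $\xi_3/\varepsilon-X$ solves \eqref{lin} with matrix ${\bf C}_\varepsilon$, zero initial data and source $({\bf C}_\varepsilon-{\bf C}_*)(\pd_tX,\pd_1X)$. By Lemma \ref{lem:en} its first derivatives tend to zero in $L^\infty_tL^2$. Since $v_3=\pd_t\xi_3+v_1\pd_1\xi_3$ and $B_3=\pd_1\xi_3/H$, we get
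\[
v_3/\varepsilon\to\pd_tX,\qquad B_3/\varepsilon\to b\,\pd_1X .
\]
By d'Alembert's formula, the periodic solution has $\pd_tX(t,x_1^*)=F(t)$. The jump $[X]$ solves the wave equation for $x_1\ne x_1^*$, with zero initial data and boundary value $\int_0^tF$. As $c_AT\le L/2$,
\[
[X]=\int_0^{t-|x_1-x_1^*|/c_A}F(t')\,dt',
\]
which gives \eqref{jump}. The last assertion follows from \eqref{jump} and assertion 3 of Theorem \ref{thm:ex}.
\end{proof}

\begin{remark}
To leading order, the sheet appears when an Alfv\'en wave reaches the bald patch, and it spreads from there in both directions at the Alfv\'en speed. Unlike a shock, it needs no steepening: its time of formation stays bounded as the amplitude tends to zero.
\end{remark}

\section{Conclusions}\label{sec:con}

We have used the Godunov--Powell symmetrization to analyze classical and relativistic ideal MHD at a conducting wall with bald patches. In three dimensions, a single bald patch rules out smooth solutions for generic smooth compatible data. With one ignorable coordinate, we constructed the solution that takes their place and proved that it develops a current-vortex sheet from arbitrarily small smooth data. This establishes the mechanism proposed by Low and Wolfson for the nonlinear compressible evolution with rigid line-tying.

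The construction is limited to subcritical flows in the geometry (G), where no separatrix meets a wall transversally. Uniqueness is proved only in the class stated in Theorem \ref{thm:ex}. Without symmetry, we have shown that smoothness fails but have not constructed the resulting singular solution.

\end{document}
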